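\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,dsfont}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\1}{\mathds{1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Uniform high energy bounds]{Uniform high energy bounds for the spectral gaps\\ and the density of states of Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

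\begin{abstract}
The Bethe--Sommerfeld property fails for general bounded potentials: their spectrum can have gaps at arbitrarily high energies. We prove that in dimensions $d\geq2$ these gaps nevertheless close at a universal rate. Near the energy $E$ their length is $O(E^{-1/3}(\log E)^{4/3})$, with a constant depending only on $d$ and the supremum norm of the potential. Behind this are two-term asymptotics for the integrated density of states, valid for all bounded stationary potentials without smoothness, periodicity or Diophantine assumptions. In two dimensions the power of $E$ in our uniform remainder bound is optimal.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $V\colon\R^d\to\R$ be measurable with $|V|\leq v$, and let $H_V=-\Delta+V$ in $L^2(\R^d)$. Since the spectrum of $-\Delta$ is a half-line,
\begin{equation}\label{eq:trivialgap}
	\dist(E,\sigma(H_V))\leq v \qquad\text{for all}\ E\geq0\,.
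\end{equation}
Similarly, whenever $H_V$ has an integrated density of states $N$, the variational principle gives
\begin{equation}\label{eq:trivialids}
	N(E)=c_d\,E^{d/2}+O(v\,E^{d/2-1})\qquad\text{as}\ E\to\infty\,.
\end{equation}
Here $c_d=(2\pi)^{-d}|\{\xi\in\R^d:|\xi|<1\}|$. For $d=1$ neither bound can be improved uniformly in $V$, because the potential $v\cos(2\sqrt E\,x)$ opens a gap of length $v+o(1)$ at the energy $E$.

For $d\geq2$ much more is true if $V$ has additional structure. The Bethe--Sommerfeld conjecture, proved for smooth periodic potentials in all dimensions by Parnovski \cite{Pa}, asserts that there are no gaps at high energies. For generic quasi-periodic potentials this is shown in \cite{KPS}. The asymptotics \eqref{eq:trivialids}, which for almost periodic operators appear in \cite{Sh}, were refined in the periodic case by Helffer and Mohamed \cite{HM}, Karpeshina \cite{Ka} and Sobolev \cite{So}, among others. Parnovski and Shterenberg \cite{PS} found a complete expansion for smooth almost periodic potentials under conditions on the frequencies. All these results use the set of frequencies of $V$ in an essential way, and their constants depend on it.

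Closest in spirit to our work are those results in which no such structure is assumed. On the line, Hartman and Putnam \cite{HP} bounded the length of the gaps in terms of the regularity of $V$, and Galkowski, Parnovski and Shterenberg \cite{GPS} expanded the local density of states for all potentials with bounded derivatives. For $d\leq3$, Bourgain and Klein \cite{BK} proved log-H\"older continuity of the density of states for all bounded $V$. In the negative direction, Damanik, Fillman and Gorodetski \cite{DFG} constructed, in every dimension, bounded limit-periodic potentials whose spectrum has measure zero. So the Bethe--Sommerfeld property itself does not extend to bounded potentials.

This leaves two questions for $d\geq2$. Does boundedness alone force the gaps to close at a definite rate? And does it force \eqref{eq:trivialids} to have a second term, with a remainder that is smaller by a power of $E$? To our knowledge both have been open. We answer them affirmatively, and for $d=2$ we determine the best uniform power in the second one. Set
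$$
\cE(E,v):=v^{4/3}\,E^{-1/3}\,\bigl(\log(E/v)\bigr)^{4/3}\,.
$$

\begin{theorem}\label{thm:gaps}
	Let $d\geq2$. There is a constant $C$, depending only on $d$, such that for all $v>0$, all measurable $V\colon\R^d\to[-v,v]$ and all $E\geq Cv$,
	$$
	\dist\bigl(E,\sigma_{\rm ess}(H_V)\bigr)\leq C\,\cE(E,v)\,.
	$$
\end{theorem}

For the second question, let $V$ be a jointly measurable random field whose law is invariant under translations by $\Z^d$. This covers alloy-type potentials and, by passing to the hull, almost periodic ones. With $\Lambda_L:=[0,L)^d$, put
$$
N(E):=\mathbb E\Tr\bigl(\1_{\Lambda_1}\1(H_V<E)\1_{\Lambda_1}\bigr)
\qquad\text{and}\qquad
\overline V:=\mathbb E\int_{\Lambda_1}V\,dx\,.
$$

\begin{theorem}\label{thm:stationary}
	Let $d\geq2$. There is a constant $C$, depending only on $d$, such that for all $v>0$, all stationary potentials with $|V|\leq v$ and all $E\geq Cv$,
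	$$
	\Bigl|N(E)-c_d\,E^{d/2}+\tfrac d2\,c_d\,\overline V\,E^{d/2-1}\Bigr|\leq C\,E^{d/2-1}\,\cE(E,v)\,.
	$$
\end{theorem}

Both theorems will be deduced from an estimate for periodic potentials in which the period plays no role. If $V$ is $L\Z^d$-periodic, we write $\overline V$ for its mean and $N_V(E):=L^{-d}\Tr(\1_{\Lambda_L}\1(H_V<E)\1_{\Lambda_L})$.

\begin{theorem}\label{thm:periodic}
	Let $d\geq2$. There is a constant $C$, depending only on $d$, such that for all $L,v>0$, all $L\Z^d$-periodic measurable $V\colon\R^d\to[-v,v]$ and all $E\geq Cv$,
	$$
	\Bigl|N_V(E)-c_d\,E^{d/2}+\tfrac d2\,c_d\,\overline V\,E^{d/2-1}\Bigr|\leq C\,E^{d/2-1}\,\cE(E,v)\,.
	$$
\end{theorem}

In the plane this is sharp up to a power of the logarithm.

\begin{theorem}\label{thm:sharp}
	Let $d=2$. There is a $c>0$ such that for every sufficiently large $E$ there are a periodic trigonometric polynomial $V\colon\R^2\to[-1,1]$ with $\overline V=0$ and an energy $E'$ with $|E'-E|\leq1/c$ for which
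	$$
	N_V(E')-\frac{E'}{4\pi}\geq c\,E^{-1/3}(\log E)^{-2/3}\,.
	$$
\end{theorem}

\begin{remark}
	We add three comments on these statements.
	\begin{enumerate}
		\item[(a)] Theorem \ref{thm:gaps} is also a weak coupling result. At a fixed positive energy, a potential of size $v\to0$ can open a gap of order $v$ if $d=1$, but only of order $(v\log(1/v))^{4/3}$ if $d\geq2$.
		\item[(b)] For a fixed smooth periodic potential, the works quoted above give smaller remainders. By Theorem \ref{thm:sharp}, in the plane those bounds cannot hold uniformly in $\|V\|_\infty$.
		\item[(c)] Our optimality result concerns the density of states for $d=2$ and the class of all bounded potentials. We do not know the best power in Theorem \ref{thm:gaps}, and for $d\geq3$ we do not expect the power in Theorem \ref{thm:periodic} to be the best one.
	\end{enumerate}
\end{remark}

Here is the idea of the proof of Theorem \ref{thm:periodic}, for $v=1$ and $E=k^2$. The low frequencies of $V$ cannot be treated perturbatively at the precision we need, and there is no arithmetic structure with which to organize the resonances. We therefore cut momentum space into cubes of a small side length $r$ and keep $V$ \emph{exactly} within each cube. On a single cube the sphere $\{|p|=k\}$ is flat up to an energy error $r^2$. As a consequence, after averaging over the position of the grid, the blocks contribute to the density of states only through their traces. This produces the term with $\overline V$.

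The main work is to show that the coupling between different cubes is negligible. This leads to expressions with the resolvents of two blocks, about whose eigenvectors nothing is known. We control one resolvent by averaging over the radial position of the grid. We control the other by averaging over the direction of propagation and moving that direction into the complex plane. The second average is what is missing for $d=1$. The resulting error is $r^2+(\log k)^2/(kr)$, and we optimize in $r$.

Deforming a contour in a monotone parameter is the method of spectral averaging, which we take from the theory of random operators \cite{KS,CH}. Decompositions of the Fermi surface into small patches are familiar from many-body theory \cite{FMRT}. The potential in Theorem \ref{thm:sharp} is a sum of many weak gratings with random signs, a design proposed on physical grounds in \cite{Ma}.

Section \ref{sec:averaging} contains the averaging estimate. It is stated in Subsection \ref{sec:key} and proved in Subsection \ref{sec:keyproof}. In Section \ref{sec:periodic} we combine it with an abstract counting lemma to obtain Theorem \ref{thm:periodic}. Theorems \ref{thm:gaps} and \ref{thm:stationary} follow in Section \ref{sec:general}, and Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}. The letters $C$ and $c$, as well as the constants implicit in $O(\cdot)$, depend only on $d$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms.

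\section{A spectral averaging estimate}\label{sec:averaging}

\subsection{The key bound}\label{sec:key}

In this section and the next, $d\geq2$, the potential $V$ is $L\Z^d$-periodic with $|V|\leq1$, and $k$ is larger than a constant depending on $d$. Replacing $L$ by a multiple, we may assume that $h:=2\pi/L\leq1/k$. The Fourier coefficients $\widehat V(\zeta)=L^{-d}\int_{\Lambda_L}V(x)e^{-i\zeta\cdot x}\,dx$, $\zeta\in h\Z^d$, satisfy $\sum_\zeta|\widehat V(\zeta)|^2\leq1$.

Let $\ell:=\log k$ and choose an odd integer $n$ such that $r:=nh$ satisfies
\begin{equation}\label{eq:r}
	\ell^2\leq kr^3\leq8\ell^2\,.
\end{equation}
We shall use the two energy scales
$$
M:=8\sqrt d\,kr\qquad\text{and}\qquad w:=200\,d\,r^2\,,
$$
the shell $\cS:=\{p\in\R^d:||p|^2-k^2|\leq M\}$, and the discrete cubes
$$
Q:=\{\xi\in h\Z^d:|\xi|_\infty<r/2\}\,,\qquad Q^\circ:=\{\xi\in h\Z^d:|\xi|_\infty\leq r/2-4/k\}\,.
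$$
The translates $Q+\gamma$, $\gamma\in r\Z^d$, partition $h\Z^d$. Moreover,
\begin{equation}\label{eq:layer}
	\#Q=n^d\qquad\text{and}\qquad\#(Q\setminus Q^\circ)\leq\frac{Cn^d}{kr}\,.
\end{equation}
For $\eta\in r\Z^d$ let $B_\eta$ be the matrix on $\C^Q$ with entries
$$
B_\eta(\xi,\xi'):=\1_{Q^\circ}(\xi)\,\widehat V(\eta+\xi-\xi')\,\1_{Q^\circ}(\xi')\,.
$$
The matrix $W:=B_0$ is Hermitian with $\|W\|\leq1$, being a compression of multiplication by $V$. We identify functions of $\xi$ with diagonal matrices and set, for $p\in\R^d$,
$$
K(p):=|p+\xi|^2-k^2+W\,,\qquad G(p):=g(K(p))\,,\qquad g(x):=(x^2+w^2)^{-1/2}\,.
$$

\begin{proposition}\label{prop:key}
	For $\eta\in r\Z^d$ let
	$$
	I_\eta:=\int_{\cS\cap(\cS-\eta)}\Tr\bigl(G(p+\eta)\,B_\eta\,G(p)\,B_\eta^*\bigr)\,dp\,.
	$$
	Then
	$$
	\sum_{\eta\in r\Z^d\setminus\{0\}}I_\eta\leq C\,n^d\,k^{d-2}\,\frac{\ell^2}{kr}\,.
	$$
\end{proposition}

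Note that $\|G(p)\|$ can be as large as $1/w$. The point of the proposition is that these singularities cost only two logarithms, whatever $W$ is.

\subsection{Three matrix inequalities}

We regard the matrices as a Hilbert space with the inner product $\langle X,Y\rangle=\Tr X^*Y$. For an operator $T$ we write $\im T=(T-T^*)/2i$. Let
$$
\mathcal D:=\{w,2w,4w,\ldots\}\cap(0,2k^3]\,,\qquad\text{so that}\quad\#\mathcal D\leq C\ell\,.
$$

\begin{lemma}\label{lem:matrix}
	\begin{enumerate}
		\item[(a)] If $A,A'$ are Hermitian and $\|A-A'\|\leq w$, then $g(A)\leq\sqrt3\,g(A')$.
		\item[(b)] If $T$ acts in a finite-dimensional Hilbert space and $\im T\geq Y>0$, then $T$ is invertible and $|\langle x,T^{-1}y\rangle|\leq\|Y^{-1/2}x\|\,\|Y^{-1/2}y\|$ for all $x,y$.
		\item[(c)] Let $A_\pm$ be Hermitian, let $\cL X:=A_+X-XA_-$, and assume that $\|\cL\|\leq k^3$. Then, for every matrix $B$,
		$$
		\int_\R\Tr\bigl(g(u+A_+)\,B\,g(u+A_-)\,B^*\bigr)\,du\leq C\ell\sum_{\lambda\in\mathcal D}\bigl(-\im\langle B,(\cL+i\lambda)^{-1}B\rangle\bigr)\,,
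		$$
		and every term in the sum is nonnegative.
	\end{enumerate}
\end{lemma}

\begin{proof}
	In (a) we have $(A')^2+w^2\leq3(A^2+w^2)$, and $t\mapsto t^{-1/2}$ is operator decreasing. In (b) the imaginary part of $Y^{-1/2}TY^{-1/2}$ is at least one, so its inverse is a contraction.

	To prove (c), we expand $B$ in eigenvectors of $A_+$ and $A_-$ and find that the left side equals $\langle B,(g*g)(\cL)B\rangle$. For $|x|\leq k^3$ there is a $\lambda\in\mathcal D$ with $\lambda\leq|x|+w\leq2\lambda$, and therefore
	$$
	(g*g)(x)\leq C\,\frac{\log(2+|x|/w)}{|x|+w}\leq C\ell\sum_{\lambda\in\mathcal D}\frac{\lambda}{x^2+\lambda^2}\,.
	$$
	Since $\lambda/(x^2+\lambda^2)=-\im(x+i\lambda)^{-1}$, the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:keyproof}

All matrices in the definition of $I_\eta$ leave $\C^{Q^\circ}$ invariant and $B_\eta$ vanishes on its orthogonal complement, so in this proof we restrict them to $\C^{Q^\circ}$. We substitute $q=p+\eta/2$. On the domain of integration both points $q\pm\eta/2$ lie in $\cS$, and hence
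\begin{equation}\label{eq:domain}
	\bigl||q|^2+\tfrac14|\eta|^2-k^2\bigr|\leq M\,,\qquad|q\cdot\eta|\leq M\,,\qquad|q|\leq2k\,,\qquad|\eta|\leq3k\,.
\end{equation}
We shall use that $\Tr(G_1BG_2B^*)$ is increasing in each of the nonnegative matrices $G_1,G_2$, and that $|\xi|\leq\sqrt d\,r/2$ on $Q$.

\medskip

\emph{Step 1. Reduction for $0<|\eta|\leq k$.} Let $\kappa:=(k^2-|\eta|^2/4)^{1/2}\in[\sqrt3k/2,k]$. Write $q=s\nu$ with $s>0$ and $\nu\in\Sph^{d-1}$, and put $u:=s^2-\kappa^2$. Then
$$
K(q\pm\eta/2)=u+2s\,\nu\cdot(\xi\pm\eta/2)\pm\eta\cdot\xi+|\xi|^2+W\,.
$$
By \eqref{eq:domain} we have $|s-\kappa|\leq10\sqrt d\,r$ and $|\nu\cdot\eta|\leq16\sqrt d\,r$. Thus $K(q\pm\eta/2)$ differs from $u+A_\pm(\nu)$ by at most $w$ in norm, where
$$
A_\pm(\nu):=2\kappa\,\nu\cdot(\xi\pm\eta/2)\pm\eta\cdot\xi+W\,.
$$
Since $dq=\frac12s^{d-2}\,du\,d\nu$, parts (a) and (c) of Lemma \ref{lem:matrix} give
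\begin{equation}\label{eq:forward1}
	I_\eta\leq Ck^{d-2}\ell\sum_{\lambda\in\mathcal D}\int_{\Sph^{d-1}}\bigl(-\im\langle B_\eta,(\cL(\nu)+i\lambda)^{-1}B_\eta\rangle\bigr)\,d\nu\,.
\end{equation}
Here
$$
\cL(\nu)=2\kappa\,\nu\cdot\zeta+\mathcal R\,,\qquad\mathcal RX=\eta\cdot(\xi+\xi')\,X+WX-XW\,,
$$
where $\zeta:=\eta+\xi-\xi'$ and functions of $(\xi,\xi')$ act by multiplying the entries $X(\xi,\xi')$.

Choose a signed coordinate vector $\mathbf e$ with $\mathbf e\cdot\eta=|\eta|_\infty$ and put $Z:=\mathbf e\cdot\zeta$. Because $|\eta|_\infty\geq r$ and $\xi,\xi'\in Q^\circ$, we have
\begin{equation}\label{eq:Z}
	Z\geq|\eta|_\infty-r+8/k\geq8/k\,.
\end{equation}
This is the reason for introducing $Q^\circ$. It follows that $|\eta\cdot(\xi+\xi')|\leq dr|\eta|_\infty\leq dr(Z+r)$. Together with $\|W\|\leq1$ and $\kappa Z/2\geq3$, this yields the operator inequalities
\begin{equation}\label{eq:R}
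	\pm\mathcal R\leq drZ+3\leq\kappa Z\,.
\end{equation}

\medskip

\emph{Step 2. Averaging over the direction.} We parametrize $\nu=\tanh(a)\,\mathbf e+\sech(a)\,\omega$, where $a\in\R$ and $\omega$ is a unit vector orthogonal to $\mathbf e$. Then $d\nu=\sech^{d-1}(a)\,da\,d\omega\leq\sech(a)\,da\,d\omega$. (If $d=2$, then $d\omega$ is counting measure on two points.) For fixed $\omega$ we have $\sech(a)\,(\cL(\nu)+i\lambda)^{-1}=T(a)^{-1}$ with the entire function
$$
T(z):=2\kappa\,\omega\cdot\zeta+2\kappa Z\sinh z+(\mathcal R+i\lambda)\cosh z\,.
$$
For $z=a+ib$ with $0\leq b\leq\pi/2$, the bound \eqref{eq:R} implies
\begin{align*}
	\im T(z)&=(2\kappa Z\cosh a+\mathcal R\sinh a)\sin b+\lambda\cosh a\cos b\\
	&\geq(\kappa Z\sin b+\lambda\cos b)\cosh a\,.
\end{align*}
By Lemma \ref{lem:matrix} (b), $T(z)^{-1}$ is analytic in this closed strip and decays exponentially as $|a|\to\infty$, uniformly in $b$. We may therefore move the line of integration to $b=\pi/2$. Using Lemma \ref{lem:matrix} (b) once more, we obtain
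$$
\Bigl|\int_\R\langle B_\eta,T(a)^{-1}B_\eta\rangle\,da\Bigr|\leq\int_\R\frac{\langle B_\eta,Z^{-1}B_\eta\rangle}{\kappa\cosh a}\,da=\frac\pi\kappa\,\langle B_\eta,Z^{-1}B_\eta\rangle\,.
$$
The integrand in \eqref{eq:forward1} is nonnegative, so we conclude that
$$
I_\eta\leq Ck^{d-3}\ell^2\sum_{\xi,\xi'\in Q^\circ}\frac{|\widehat V(\eta+\xi-\xi')|^2}{\mathbf e\cdot(\eta+\xi-\xi')}\,.
$$

It remains to sum over $\eta$. Fix $\eta$ and $\zeta$. If $\eta+\xi-\xi'=\zeta$, then $\mathbf e\cdot\xi=\mathbf e\cdot\xi'+Z-|\eta|_\infty$ lies in $(-r/2,-r/2+Z)$. Since $Z\geq h$ by \eqref{eq:Z}, there are at most $2n^{d-1}Z/h=2n^dZ/r$ such pairs $(\xi,\xi')$. Moreover, each $\zeta$ occurs for at most $2^d$ values of $\eta$, because $|\zeta-\eta|_\infty<r$. Hence
\begin{equation}\label{eq:forward2}
	\sum_{0<|\eta|\leq k}I_\eta\leq Ck^{d-3}\ell^2\,\frac{n^d}r\,\sum_\zeta|\widehat V(\zeta)|^2\leq Cn^dk^{d-2}\,\frac{\ell^2}{kr}\,.
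\end{equation}

\medskip

\emph{Step 3. The range $k<|\eta|\leq3k$.} Now write $q=t\,\eta/|\eta|+\rho\,\omega$, where $\rho>0$ and $\omega$ is a unit vector orthogonal to $\eta$, and put $u:=t|\eta|$. By \eqref{eq:domain}, $|t|\leq8\sqrt d\,r$ and $\rho\leq2k$. We have
$$
K(q\pm\eta/2)=\pm u+A_\pm(\rho,\omega)+t^2+2t\,\xi\cdot\eta/|\eta|\,,
$$
where
$$
A_\pm(\rho,\omega):=\rho^2+2\rho\,\omega\cdot\xi+|\xi\pm\eta/2|^2-k^2+W\,,
$$
and the terms containing $t$ have norm at most $w$. Since $g$ is even, $g(-u+A_-)=g(u-A_-)$. We apply Lemma \ref{lem:matrix} (a), and then Lemma \ref{lem:matrix} (c) to the pair $A_+,-A_-$. With $dq=|\eta|^{-1}\rho^{d-2}\,du\,d\rho\,d\omega$, this gives
$$
I_\eta\leq Ck^{d-3}\ell\sum_{\lambda\in\mathcal D}\int\int_0^\infty\bigl(-\im\langle B_\eta,(\cL(\rho,\omega)+i\lambda)^{-1}B_\eta\rangle\bigr)\,d\rho\,d\omega\,.
$$
Here $\cL(\rho,\omega)=2\rho^2+2\rho\,\omega\cdot(\xi+\xi')+\mathcal R'$ with a Hermitian operator $\mathcal R'$ that is independent of $\rho$.

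For $\rho=a+ib$ with $0\leq b\leq a$ we have $2b\sqrt d\,r\leq2b^2+dr^2/2\leq2ab+\lambda/2$, and so
$$
\im\bigl(\cL(\rho,\omega)+i\lambda\bigr)\geq4ab-2b\sqrt d\,r+\lambda\geq2ab+\lambda/2\,.
$$
The resolvent is thus analytic in this sector, and it decays like $|\rho|^{-2}$ at infinity. Rotating the contour to the ray $b=a$, we bound the integral in $\rho$ by
$$
\sqrt2\,\|B_\eta\|_2^2\int_0^\infty\frac{da}{2a^2+\lambda/2}\leq C\lambda^{-1/2}\,\|B_\eta\|_2^2\,.
$$
Finally, $\sum_{\lambda\in\mathcal D}\lambda^{-1/2}\leq C/r$ and $\sum_\eta\|B_\eta\|_2^2\leq n^d$. Therefore
$$
\sum_{k<|\eta|\leq3k}I_\eta\leq Cn^dk^{d-2}\,\frac{\ell}{kr}\,.
$$
Together with \eqref{eq:forward2} this proves the proposition.\qed

\section{Proof of the asymptotics in the periodic case}\label{sec:periodic}

\subsection{An abstract counting lemma}

We write $n_-(A)$ for the number of negative eigenvalues of $A$, and $n(|A|\leq w)$ for the number of its eigenvalues in $[-w,w]$, always with multiplicity. The following lemma is a form of the Birman--Schwinger principle for an energy inside the spectrum.

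\begin{lemma}\label{lem:counting}
	Let $K,D_1,D_2,S$ be Hermitian matrices with $\|S\|\leq w/4$, and let $G=g(K)$. Then
	\begin{multline*}
		\bigl|n_-(K+D_1+D_2+S)-n_-(K)\bigr|\\
		\leq n(|K|\leq w)+64\,\|G^{1/2}D_1G^{1/2}\|_2^2+8\,\|G^{1/2}D_2G^{1/2}\|_1\,.
	\end{multline*}
\end{lemma}

\begin{proof}
	Let $m$ be the sum of the last two terms. The two matrices $G^{1/2}D_jG^{1/2}$ have together at most $m$ eigenvalues of modulus larger than $1/8$. Since $G^{-1}\geq w$, there is a subspace of codimension at most $m$ on which
	$$
	|\langle x,(D_1+D_2+S)x\rangle|\leq\tfrac12\langle x,G^{-1}x\rangle\,.
	$$
	We have $\frac12(t^2+w^2)^{1/2}<|t|$ for $|t|>w$. Hence $K+D_1+D_2+S$ is negative definite on the intersection of this subspace with the range of $\1(K<-w)$, and positive definite on its intersection with the range of $\1(K>w)$. The variational principle now gives the lower and the upper bound.
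\end{proof}

\subsection{Proof of Theorem \ref{thm:periodic}}

The assertion is invariant under the scaling $x\mapsto x/\sqrt v$, so we may assume that $v=1$. Let $E=k^2$. We use the notation of Subsection \ref{sec:key}. In view of \eqref{eq:r}, we have to show that
\begin{equation}\label{eq:goal}
	N_V(E)=c_dk^d-\tfrac d2\,c_d\,\overline V\,k^{d-2}+O(k^{d-2}r^2)\,.
\end{equation}

\medskip

\emph{Step 1. Reduction to the shell.} For $\theta\in\R^d$ let $T_\theta$ be multiplication by $|\xi+\theta|^2-k^2$ in $\ell^2(h\Z^d)$, and let $V$ act in this space by convolution with $\widehat V$. By Floquet theory \cite[Section XIII.16]{RS},
$$
N_V(E)=(2\pi)^{-d}\int_{[0,h)^d}n_-(T_\theta+V)\,d\theta\,.
$$
The integrand is $h\Z^d$-periodic. Thus $N_V(E)=\langle n_-(T_\theta+V)\rangle$, where
$$
\langle F\rangle:=(2\pi n)^{-d}\int_{[0,r)^d}F(\theta)\,d\theta\,.
$$
We shall repeatedly use the unfolding identity
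\begin{equation}\label{eq:unfold}
	\Bigl\langle\sum_{\gamma\in r\Z^d}F(\theta+\gamma)\Bigr\rangle=(2\pi n)^{-d}\int_{\R^d}F(p)\,dp\,.
\end{equation}

Given $\theta$, we call $\gamma\in r\Z^d$ \emph{active} if $\theta+\gamma\in\cS$. Let $P$ be the projection onto the union of the cubes $Q+\gamma$ with $\gamma$ active. On all other cubes we have $|T_\theta|\geq M/2$. Indeed, $||p+\xi|^2-|p|^2|\leq M/2$ for $|p|\leq2k$ and $\xi\in Q$, and the case $|p|>2k$ is obvious. Consequently, the compression of $T_\theta+sV$ to the range of $P^\perp$ is invertible for all $s\in[0,1]$, with an inverse of norm at most $4/M$. In particular, its number of negative eigenvalues does not depend on $s$. Taking the Schur complement, we obtain
\begin{equation}\label{eq:schur}
	n_-(T_\theta+V)=n_-(P^\perp T_\theta)+n_-\bigl(P(T_\theta+V)P+S\bigr)\,,
\end{equation}
where $S$ is Hermitian on the range of $P$ and $\|S\|\leq4/M\leq w/4$.

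Let $\Pi_\gamma$ be the projection onto $Q^\circ+\gamma$. With all sums over active indices, put $\Pi:=\sum\Pi_\gamma$ and $\Pi':=P-\Pi$. Then $P(T_\theta+V)P=K+D_1+D_2$, where
$$
K:=\bigoplus_\gamma K(\theta+\gamma)\,,\qquad D_1:=\sum_{\gamma\neq\gamma'}\Pi_\gamma V\Pi_{\gamma'}\,,\qquad D_2:=\Pi'VP+\Pi V\Pi'\,.
$$
Let $G:=g(K)$. Since $c_dk^d=\langle n_-(P^\perp T_\theta)+n_-(PT_\theta)\rangle$, identity \eqref{eq:schur} and Lemma \ref{lem:counting} imply
\begin{multline}\label{eq:master}
	\Bigl|N_V(E)-c_dk^d-\bigl\langle n_-(K)-n_-(PT_\theta)\bigr\rangle\Bigr|\\
	\leq\Bigl\langle n(|K|\leq w)+64\,\|G^{1/2}D_1G^{1/2}\|_2^2+8\,\|G^{1/2}D_2G^{1/2}\|_1\Bigr\rangle\,.
\end{multline}

\medskip

\emph{Step 2. The main term.} Write $p\in\cS$ as $p=s\nu$ with $\nu\in\Sph^{d-1}$ and put $u:=s^2-k^2\in[-M,M]$. Then $|s-k|\leq8\sqrt d\,r$ and $dp=\frac12k^{d-2}(1+O(r/k))\,du\,d\nu$. Moreover,
\begin{equation}\label{eq:flat}
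	\|K(p)-u-A(\nu)\|\leq w\,,\qquad\text{where}\quad A(\nu):=2k\,\nu\cdot\xi+W\,.
\end{equation}
The same estimate holds for the free block $K_0(p):=K(p)-W$ and $A(\nu)-W$.

Let $a_j(\nu)$ and $b_j(\nu)$, $1\leq j\leq n^d$, be the eigenvalues of $A(\nu)$ and $A(\nu)-W$ in increasing order. They lie in $[-M/2,M/2]$ and satisfy $|a_j-b_j|\leq1$. By \eqref{eq:flat}, the $j$-th eigenvalues of $K(p)$ and $K_0(p)$ are within distance $w$ of $u+a_j(\nu)$ and $u+b_j(\nu)$, respectively. Integrating first in $u$ and using $r/k\leq w$, we find
$$
\int_\cS\bigl(n_-(K(p))-n_-(K_0(p))\bigr)\,dp=\frac{k^{d-2}}2\int_{\Sph^{d-1}}\sum_j\bigl(b_j(\nu)-a_j(\nu)+O(w)\bigr)\,d\nu\,.
$$
Now $\sum_j(b_j-a_j)=-\Tr W=-\overline V\,\#Q^\circ$ and $(2\pi)^{-d}|\Sph^{d-1}|=d\,c_d$. With \eqref{eq:layer} and \eqref{eq:unfold} we conclude that
\begin{equation}\label{eq:main}
	\bigl\langle n_-(K)-n_-(PT_\theta)\bigr\rangle=-\tfrac d2\,c_d\,\overline V\,k^{d-2}+O\Bigl(k^{d-2}\Bigl(w+\frac1{kr}\Bigr)\Bigr)\,.
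\end{equation}

\medskip

\emph{Step 3. The remainders.} If the $j$-th eigenvalue of $K(p)$ lies in $[-w,w]$, then $|u+a_j(\nu)|\leq2w$. Hence
\begin{equation}\label{eq:err0}
	\langle n(|K|\leq w)\rangle\leq Ck^{d-2}w\,.
\end{equation}

The block of $D_1$ that maps the cube $Q+\gamma$ to the cube $Q+\gamma+\eta$ is $B_\eta$. Therefore \eqref{eq:unfold} and Proposition \ref{prop:key} give
\begin{equation}\label{eq:err1}
	\bigl\langle\|G^{1/2}D_1G^{1/2}\|_2^2\bigr\rangle=(2\pi n)^{-d}\sum_{\eta\neq0}I_\eta\leq Ck^{d-2}\,\frac{\ell^2}{kr}\,.
\end{equation}

We turn to $D_2$. Let $J\geq\Pi'$ be the projection onto the periodic set $(Q\setminus Q^\circ)+r\Z^d$. The compression of $J+VJV$ to a cube $Q+\gamma$ is a nonnegative matrix $X$ that depends neither on $\gamma$ nor on $\theta$. Every translate of $Q$ by an element of $h\Z^d$ contains exactly $\#(Q\setminus Q^\circ)$ points of this periodic set, so
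$$
\Tr X=\#(Q\setminus Q^\circ)\Bigl(1+\sum_\zeta|\widehat V(\zeta)|^2\Bigr)\leq\frac{Cn^d}{kr}\,.
$$
Since $G$ is block diagonal and commutes with $\Pi$,
$$
\|G^{1/2}D_2G^{1/2}\|_1\leq2\,\|G^{1/2}\Pi'\|_2\,\|\Pi'VPG^{1/2}\|_2\leq\sum_{\gamma\ \text{active}}\Tr\bigl(G(\theta+\gamma)X\bigr)\,.
$$
By \eqref{eq:flat} and Lemma \ref{lem:matrix} (a), $G(p)\leq\sqrt3\,g(u+A(\nu))$. By the spectral theorem, $\int_{-M}^Mg(u+A(\nu))\,du\leq C\ell$. Thus
\begin{equation}\label{eq:err2}
	\bigl\langle\|G^{1/2}D_2G^{1/2}\|_1\bigr\rangle\leq Cn^{-d}k^{d-2}\,\ell\,\Tr X\leq Ck^{d-2}\,\frac{\ell}{kr}\,.
\end{equation}

We insert \eqref{eq:main}--\eqref{eq:err2} into \eqref{eq:master}. Since $\ell^2/(kr)\leq r^2$ by \eqref{eq:r}, we arrive at \eqref{eq:goal}.\qed

\section{Consequences for general bounded potentials}\label{sec:general}

We now remove the periodicity assumption. By scaling we may again take $v=1$, the only effect being that the lattice of stationarity in Theorem \ref{thm:stationary} is dilated. For an arbitrary measurable $V\colon\R^d\to[-1,1]$, let $V_L$ be the $L\Z^d$-periodic extension of $V|_{\Lambda_L}$ and set
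$$
\mathcal N_L(E):=L^{-d}\Tr\bigl(\1_{\Lambda_L}\1(H_V<E)\1_{\Lambda_L}\bigr)\,,\qquad
\Phi_L(E):=c_dE^{d/2}-\tfrac d2\,c_d\,\overline{V_L}\,E^{d/2-1}\,.
$$
We claim that for all $E\geq C$,
\begin{equation}\label{eq:general}
	\limsup_{L\to\infty}\,|\mathcal N_L(E)-\Phi_L(E)|\leq CE^{d/2-1}\,\cE(E,1)\,.
\end{equation}

Let $t>0$. By the Feynman--Kac formula, the heat kernels of $H_V$ and $H_{V_L}$ are bounded by $e^t(4\pi t)^{-d/2}$. Their difference at $(x,x)$, $x\in\Lambda_L$, is at most this number times the probability that the Brownian bridge from $x$ to $x$ leaves $\Lambda_L$. The average of this probability over $x\in\Lambda_L$ tends to zero as $L\to\infty$. So the Laplace transforms of the measures $d\mathcal N_L$ and $dN_{V_L}$ are bounded uniformly in $L$, and their difference tends to zero for each $t>0$.

Both measures are supported in $[-1,\infty)$. If $f$ is continuous and compactly supported, then $e^\lambda f(\lambda)$ is a uniform limit on $[-1,\infty)$ of polynomials in $e^{-\lambda}$. It follows that $\int f\,d\mathcal N_L-\int f\,dN_{V_L}\to0$. For every $\varepsilon>0$ we thus have
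$$
N_{V_L}(E-\varepsilon)-o(1)\leq\mathcal N_L(E)\leq N_{V_L}(E+\varepsilon)+o(1)\qquad\text{as}\ L\to\infty\,.
$$
Applying Theorem \ref{thm:periodic} to $V_L$ and letting $\varepsilon\to0$, we obtain \eqref{eq:general}.

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
	Let $E$ be large and suppose that $[E-\delta,E+\delta]$ does not meet $\sigma_{\rm ess}(H_V)$, where $0<\delta\leq E/2$. The spectral projection of this interval has finite rank, so $\mathcal N_L(E+\delta)-\mathcal N_L(E-\delta)\to0$. On the other hand, $\Phi_L(E+\delta)-\Phi_L(E-\delta)\geq cE^{d/2-1}\delta$ for all $L$. By \eqref{eq:general}, $\delta\leq C\,\cE(E,1)$. Since this bound is smaller than $E/2$ for large $E$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stationary}]
	Let $L$ run through the multiples of the side length of the lattice of stationarity. Then $\mathbb E\,\mathcal N_L(E)=N(E)$ and $\mathbb E\,\overline{V_L}=\overline V$. By the heat kernel bound, $\mathcal N_L(E)$ is bounded uniformly in $L$ and in the realization of $V$. The assertion therefore follows from \eqref{eq:general} and Fatou's lemma.
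\end{proof}

\section{Optimality in two dimensions}\label{sec:sharp}

In this final section we prove Theorem \ref{thm:sharp}. Let $d=2$, let $E=k^2$ be large, and put
$$
\tau:=(k\log k)^{-2/3}\,,\qquad m:=\lfloor k/\sqrt\tau\rfloor\,,\qquad h:=\tau/k\,,\qquad z:=E+i\tau\,.
$$
Below, $\alpha>0$ is a small absolute constant, and $C$ and $c$ do not depend on it until it is fixed at the end.

\medskip

\emph{Step 1. The potential.} For $j\in\Z/2m\Z$ let $\eta_j^0:=2k(\cos\frac{\pi j}m,\sin\frac{\pi j}m)$. Choose $\eta_j\in h\Z^2$ with $|\eta_j-\eta_j^0|\leq h$ and $\eta_{j+m}=-\eta_j$. These points are distinct and satisfy $|\eta_j|^2=4E+O(\tau)$. With signs $\sigma_j=\sigma_{j+m}\in\{\pm1\}$, let
$$
V(x):=\alpha\tau\sum_{j\in\Z/2m\Z}\sigma_j\,e^{i\eta_j\cdot x}\,.
$$
This function is real-valued, has period $2\pi/h$ and has mean zero.

We choose $\sigma_1,\ldots,\sigma_m$ independently at random, following Salem and Zygmund \cite{SZ}. The period and the bound $|\nabla V|\leq Cmk$ are polynomial in $k$, so it suffices to control $V$ on a net of $k^C$ points. Hoeffding's inequality and a union bound then provide signs for which
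$$
\|V\|_\infty\leq C\alpha\tau\sqrt{m\log k}\leq C\alpha\,.
$$
This is at most one if $\alpha$ is small.

\medskip

\emph{Step 2. Norm bounds.} In $\ell^2(h\Z^2)$ let $R_\theta$ be multiplication by $(|\xi+\theta|^2-z)^{-1}$, and let $A_\theta:=R_\theta^{1/2}VR_\theta^{1/2}$ for some choice of the square root. We write $\tr X:=(2\pi)^{-2}\int_{[0,h)^2}\Tr X_\theta\,d\theta$ and $a(p):=||p|^2-z|$. We claim that
\begin{equation}\label{eq:Abounds}
	\sup_\theta\|A_\theta\|\leq C\alpha\qquad\text{and}\qquad\tr A^*A\leq C\alpha^2\tau\,.
\end{equation}

The Schur test with the weight $a(\xi+\theta)^{-1/2}$ gives $\|A_\theta\|\leq\alpha\tau\sup_p\sum_ja(p+\eta_j)^{-1}$. If $|p|\notin[k/2,4k]$, the sum is at most $Cm/k^2\leq C/\tau$. Otherwise, $|p+\eta_j|^2=|p+\eta_j^0|^2+O(\tau)$ and therefore
$$
a(p+\eta_j)\geq c\bigl(\tau+k^2\,|\cos(\pi j/m-\varphi)-\beta|\bigr)
$$
with real numbers $\varphi,\beta$ depending only on $p$. If $\cos\psi$ is the point of $[-1,1]$ nearest to $\beta$, then $|\cos x-\beta|\geq c\,\dist(x,\{\pm\psi\}+2\pi\Z)^2$. Since $k^2/m^2\geq\tau$, the sum is at most $C\sum_{l\geq0}(\tau+\tau l^2)^{-1}\leq C/\tau$. This proves the first bound in \eqref{eq:Abounds}.

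For the second one we write
$$
\tr A^*A=\frac{\alpha^2\tau^2}{(2\pi)^2}\sum_j\int_{\R^2}\frac{dq}{a(q+\eta_j/2)\,a(q-\eta_j/2)}\,.
$$
Fix $\eta=\eta_j$ and rotate the coordinates so that $\eta$ points along the first axis. Then $a(q\pm\eta/2)\geq c(||q|^2\pm|\eta|q_1|+\tau)$, and by symmetry it suffices to consider $q_1\geq0$. The region $|q|\geq k/2$, where $a(q+\eta/2)\geq c|q|^2$, contributes at most $Ck^{-2}\log k$. In the region $|q|\leq k/2$ we substitute $x=|q|^2-|\eta|q_1$ for $q_1$. There $|\partial x/\partial q_1|\geq k/2$ and $|q|^2+|\eta|q_1\geq\max\{|x|,q_2^2\}$, so the contribution is at most
$$
\frac Ck\iint_{\R^2}\frac{dx\,dq_2}{(q_2^2+|x|+\tau)(|x|+\tau)}\leq\frac C{k\sqrt\tau}\,.
$$
As there are $2m\leq2k/\sqrt\tau$ values of $j$, the second bound in \eqref{eq:Abounds} follows.

\medskip

\emph{Step 3. The second order term.} The identity $(XY)^{-1}=\int_0^1(sX+(1-s)Y)^{-2}\,ds$, valid for $X,Y$ in the lower half-plane, gives
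$$
\int_{\R^2}\frac{dq}{(|q+\eta_j/2|^2-z)(|q-\eta_j/2|^2-z)}=\pi\int_0^1\frac{ds}{s(1-s)|\eta_j|^2-z}\,.
$$
The last integrand has positive imaginary part, which is at least $c/\tau$ for $|s-1/2|\leq\sqrt\tau/k$. Summing over $j$, we get
\begin{equation}\label{eq:second}
	\im\tr A^2\geq c\,\alpha^2\tau^2\,\frac m{k\sqrt\tau}\geq c\,\alpha^2\tau\,.
\end{equation}

\medskip

\emph{Step 4. Conclusion.} Let $N_0(\lambda):=\max\{\lambda,0\}/(4\pi)$. We differentiate the eigenvalues of the fiber operators $|\xi+\theta|^2+sV$ with respect to $s$ and integrate over $s\in[0,1]$. This gives
$$
\int_\R\frac{\tau\,(N_V(\lambda)-N_0(\lambda))}{(\lambda-E)^2+\tau^2}\,d\lambda=-\int_0^1\tr\bigl(V\im(|\xi+\theta|^2+sV-z)^{-1}\bigr)\,ds\,.
$$
For small $\alpha$ the resolvent equals $R_\theta+\sum_{l\geq1}(-s)^lR_\theta^{1/2}A_\theta^lR_\theta^{1/2}$, where the sum converges in trace norm. The term $R_\theta$ does not contribute because $\overline V=0$. By \eqref{eq:Abounds} and \eqref{eq:second}, the right side is therefore
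$$
\im\sum_{l\geq2}\frac{(-1)^l}l\,\tr A^l\geq(c\alpha^2-C\alpha^3)\,\tau\,.
$$
We fix $\alpha$ so small that this is at least $c_1\tau$ with some $c_1>0$.

By the variational principle, $|N_V-N_0|\leq1/(4\pi)$ everywhere. So the region $|\lambda-E|\geq1/c_1$ contributes at most $c_1\tau/2$ to the integral on the left. The kernel has total mass $\pi$, and hence there is an $E'$ with $|E'-E|\leq1/c_1$ and $N_V(E')-N_0(E')\geq c_1\tau/(4\pi)$. Since $\tau\geq E^{-1/3}(\log E)^{-2/3}$, this proves Theorem \ref{thm:sharp}.\qed

\end{document}
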